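\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bp}{\mathbf p}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\off}{\text{ off }}

\title{\bf Percolation on hyperbolic groups beyond the $L^2$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Cayley graph of a nonamenable group, and let $p_{2\to2}$ be the value of $p$ at which the matrix of connection probabilities for Bernoulli percolation on $G$ stops being bounded on $\ell^2$. This value is at most the uniqueness threshold $p_u$. The corresponding thresholds for branching random walk always agree, and Hutchcroft and Pan proved that $p_{2\to2}=p_u$ on the product of a tree with $\mathbb Z^d$. We prove that $p_{2\to2}<p_u$ on every Cayley graph of every non-elementary hyperbolic group. We also find the critical exponents at $p_{2\to2}$, and show that the Hausdorff dimension of the limit set of a cluster does not jump there.
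\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a Cayley graph of a finitely generated group. In \emph{Bernoulli bond percolation} on $G$, the edges are independently declared open with probability $p$, and the components of the open subgraph are called clusters. The \textbf{critical probability} $p_c$ and the \textbf{uniqueness threshold} $p_u$ are the infima of the values of $p$ for which there is almost surely at least one, respectively exactly one, infinite cluster. Let $\tau_p(x,y)$ be the probability that $x$ and $y$ are in the same cluster, and let $T_p$ be the matrix with these entries. The \textbf{$L^2$ threshold} is
\[
p_{2\to2}=\sup\bigl\{p:\|T_p\|_{2\to2}<\infty\bigr\},
\]
where the norm is the operator norm on $\ell^2(V)$. One always has $p_c\le p_{2\to2}\le p_u$.

Hutchcroft \cite{HutHyp} introduced this threshold as a route to the conjecture of Benjamini and Schramm \cite{BS96} that $p_c<p_u$ on nonamenable graphs, and proved that $p_c<p_{2\to2}$ in the Gromov hyperbolic case. See \cite{HutL2} for many consequences. A recent preprint \cite{OAI} proves $p_c<p_{2\to2}$ for all nonamenable quasi-transitive graphs. These results leave open the other half of the picture: \emph{for which graphs is $p_{2\to2}=p_u$?} See \cite[Section 6.2]{HutHyp} and \cite{HP} for discussion.

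The question asks whether uniqueness sets in for the same reason that branching random walk becomes recurrent. For a symmetric branching random walk with transition matrix $P$ and mean offspring $\mu$, the analogue of $T_p$ is $\sum_n\mu^nP^n$. It becomes unbounded at $\mu=\|P\|^{-1}$, which is also the recurrence threshold \cite{BP}. The mechanism, known as \emph{backscattering} \cite{LS97}, is that above this value there are exponentially many ways to travel far away and come back. On hyperbolic groups it forces the dimension of the limit set to jump from at most half the dimension of the boundary to the full dimension \cite{SWX}.

Hutchcroft and Pan \cite{HP} showed that percolation behaves in this way on products of regular trees with infinite amenable Cayley graphs, and on the lamplighter graph over a tree: there $p_{2\to2}=p_u$. The graphs known to behave differently are those where $p_u$ is accessible by other means. With infinitely many ends one has $p_u=1$, and graphs with few cycles can be handled by counting (see \cite{Lyons}). For planar hyperbolic graphs one can use duality \cite{BSplane,Lalley}. To our knowledge the question was open for hyperbolic groups in general, and already for cocompact lattices in hyperbolic $3$-space. We answer it for all hyperbolic groups that are \textbf{non-elementary}, meaning not virtually cyclic.

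\begin{theorem}\label{thm:main}
Let $G$ be the Cayley graph of a non-elementary hyperbolic group with respect to any finite generating set. Then $p_{2\to2}<p_u$.
\end{theorem}

The theorem covers infinite hyperbolic groups with property (T), such as cocompact lattices in $\mathrm{Sp}(2,1)$. These have cost $1$ \cite{HPete} and do not have a unique infinite cluster at $p_u$ \cite{LS99}, just as for the product of a tree with $\mathbb Z^d$. So these two properties do not imply that $p_{2\to2}=p_u$.

\medskip

Theorem~\ref{thm:main} follows from a description of the two-point function that is valid on both sides of $p_{2\to2}$. Write $p_0=1/\deg(G)$, so that $p_0<p_c$.

\begin{theorem}\label{thm:twopoint}
Let $G$ be as in Theorem~\ref{thm:main}. There exist $p^+\in(p_{2\to2},1)$ and positive constants $c,C$ such that the following hold for all $p_0\le p\le q\le p^+$ and all vertices $x,z$.
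\begin{enumerate}
\item $\tau_p(x,z)\le e^{-c\,d(x,z)}$.
\item $\tau_p(x,z)\le C\,\tau_p(x,y)\tau_p(y,z)$ for every $y$ on a geodesic from $x$ to $z$.
\item $e^{c(q-p)d(x,z)}\le \tau_q(x,z)/\tau_p(x,z)\le e^{C(q-p)d(x,z)}$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:further} we deduce that $\|T_p\|_{2\to2}$ diverges like $(p_{2\to2}-p)^{-2}$, and that the dimension of the limit set of an infinite cluster is a Lipschitz function of $p$ across $p_{2\to2}$.

\medskip
\noindent\textbf{About the proof.}
We start from the idea used by Hutchcroft \cite{HutBRW} to show that two branching random walks at the recurrence threshold have finite intersection. He approaches the threshold from below, where the intersection is easily seen to be finite. He then applies a version for trees of the \emph{Magic Lemma} of Benjamini and Schramm \cite{BeSc}, which says that a finite set branches very little as seen from most of its points. This information is uniform over all finite sets, so it survives in the limit.

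For percolation, two independent clusters have an intersection of finite expected size when $p<p_{2\to2}$. We apply the Magic Lemma, on a geodesic spanning tree of $G$, to the level sets of $\tau_p$. In the limit we find that $\tau_{p_{2\to2}}$ lies in weak $\ell^2$ (Section~\ref{sec:magic}). This estimate is the only property of $p_{2\to2}$ that the rest of the proof uses.

Next we show that open paths stay close to geodesics (Section~\ref{sec:paths}), by adapting the random barriers with which Gou\"ezel \cite{Gou}, building on \cite{GL}, proved the inequalities of Ancona \cite{Anc} at the spectral radius. We then show that backscattering is suppressed (Section~\ref{sec:arms}). A long excursion can only be pivotal if two distinct clusters run side by side along a geodesic, and this has an extra exponential cost. All of this is done with edge-dependent parameters, so that we can cross $p_{2\to2}$ one edge at a time (Section~\ref{sec:complete}). That last step is a bootstrap of the kind familiar from the lace expansion \cite{HS}.

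\begin{remark}
We do not identify $p_u$, and we make no claim about the interval $(p^+,p_u)$. The proof does not use the inequality $p_c<p_{2\to2}$.
\end{remark}

\section{Background on hyperbolic groups and percolation}

From now on $G$ is a Cayley graph of a non-elementary hyperbolic group $\Gamma$ with identity $o$. The letters $c,C$ denote positive constants that depend only on $G$ and may change from line to line, and $\asymp$ denotes equality up to such constants. We write $|x|=d(o,x)$ and $S_r=\{x:|x|=r\}$. We write $B(Y,r)$ for the set of vertices within distance $r$ of a vertex or set $Y$.

The \textbf{Gromov product} is $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$, and we omit $w$ when $w=o$. Hyperbolicity means that for some integer $\delta\ge1$,
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for all }w,x,y,z.
\end{equation}
We use two standard facts. First \cite{Coo}, there is $v>0$ such that
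\begin{equation}\label{eq:growth}
e^{vr}\le|S_r|\le|B(o,r)|\le Ce^{vr}\qquad\text{for all integers } r\ge0.
\end{equation}
Second \cite{GH,Vai}, there are $\eps>0$ and a \textbf{visual metric} $\varrho$ on the compactification $\Gamma\cup\partial\Gamma$ such that
\begin{equation}\label{eq:visual}
\varrho(x,y)\asymp e^{-\eps(x|y)}\qquad\text{for all }x\ne y.
\end{equation}
We fix $\eps$ and $\varrho$ throughout. If $\gamma$ is a geodesic, $\gamma_k$ denotes its vertex at distance $k$ from the start.

\begin{lemma}\label{lem:geom}
Let $\gamma$ be a geodesic from $x$ to $z$, and let $y$ be a vertex.
\begin{enumerate}
\item $d(y,\gamma_k)\le|d(x,y)-k|+2(x|z)_y+2\delta$ for all $0\le k\le d(x,z)$.
\item The vertex $w=\gamma_{\lfloor(y|z)_x\rfloor}$, called the \textbf{projection} of $y$ to $\gamma$, satisfies
\[
d(y,w)\le(x|z)_y+3\delta,\qquad (x|y)_w\le2\delta,\qquad (z|y)_w\le2\delta.
\]
\item If $\gamma'$ is a geodesic from $x$ to $y$ and $k\le(y|z)_x$, then $d(\gamma_k,\gamma'_k)\le4\delta$.
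\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:hyp}, $(y|\gamma_k)_x\ge\min\{(y|z)_x,k\}-\delta$. Items 1 and 2 follow by expanding the Gromov products, using $(y|z)_x+(x|z)_y=d(x,y)$. For item 3, two applications of \eqref{eq:hyp} give $(\gamma_k|\gamma'_k)_x\ge k-2\delta$.
\end{proof}

The next lemma is a counting form of \cite[Lemma 2.4]{Gou}.

\begin{lemma}\label{lem:align}
There is an integer $D$ such that, for every $r>D$ and $a,b\in\Gamma$, at least three quarters of the elements $f\in S_r$ satisfy $|afb|\ge|a|+r+|b|-D$. We call such triples $(a,f,b)$ \textbf{aligned}.
\end{lemma}

\begin{proof}
Fix $u\in\Gamma$ and an integer $k$. By Lemma~\ref{lem:geom}(3), the elements $f\in S_r$ with $(u|f)\ge k$ lie in one ball of radius $r-k+4\delta$. By \eqref{eq:growth} we can choose $k$, independently of $u$ and $r$, so that there are at most $|S_r|/8$ of them. Let $D=4k+2\delta$.

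At least three quarters of the $f\in S_r$ have $(a^{-1}|f)<k$ and $(f^{-1}|b)<k$. For such $f$ we have $|fb|\ge r+|b|-2k$ and $(f|fb)>r-k>k+\delta$. Then \eqref{eq:hyp} gives $(a^{-1}|fb)\le k+\delta$, and so $|afb|=d(a^{-1},fb)\ge|a|+r+|b|-D$.
\end{proof}

For $\bp\in[p_0,1]^E$, let $\P_\bp$ be the product measure under which each edge $e$ is open with probability $\bp_e$. Let $\tau_\bp(x,y)=\P_\bp(x\lr y)$ and $\tau_\bp(x)=\tau_\bp(o,x)$. We write $x\lr y\off Z$ if some open path from $x$ to $y$ has no vertex in $Z$. We use three standard tools, for which see \cite[Chapter 2]{Gri}.
\begin{itemize}
\item \emph{Harris' inequality:} increasing events are positively correlated.
\item \emph{The BK inequality:} the probability that several connections are realised by edge-disjoint open paths is at most the product of their probabilities.
\item \emph{Russo's formula:} $\partial\tau_\bp(x,z)/\partial\bp_e=\P_\bp(e\text{ is pivotal for }x\lr z)$.
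\end{itemize}
Harris' inequality gives
\begin{equation}\label{eq:harris}
\tau_\bp(x,z)\ge\tau_\bp(x,y)\tau_\bp(y,z)\ge p_0^{d(x,y)}\tau_\bp(y,z).
\end{equation}
The function $p\mapsto\tau_p(x)$ is left-continuous, being a supremum of increasing polynomials. We abbreviate $p_*=p_{2\to2}$ and $\tau_*=\tau_{p_*}$.

\section{Proof of the main theorems}

\subsection{The two-point function at the threshold via the Magic Lemma}\label{sec:magic}

The goal of this subsection is the following estimate.

\begin{prop}\label{prop:weak}
We have $|\{x:\tau_*(x)\ge t\}|\le Ct^{-2}$ for every $t>0$.
\end{prop}

We need a rooted variant of the Magic Lemma for trees of \cite[Section 3.2]{HutBRW}, which has a short proof by mass transport. Let $A$ be a finite set of vertices in a locally finite rooted tree. Call a vertex \textbf{occupied} if it or one of its descendants is in $A$. Let $n_r(w)$ be the number of occupied descendants of $w$ that are exactly $r$ generations below $w$.

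\begin{lemma}[Magic Lemma]\label{lem:magic}
For $r\ge1$ and $k\ge2$, at most $2r|A|/k$ vertices $w$ have $n_r(w)\ge k$.
\end{lemma}

\begin{proof}
Let each of the finitely many occupied vertices send unit mass to its $r$th ancestor, if it has one. Comparing mass received with mass sent gives $\sum_{w\text{ occupied}}(n_r(w)-1)\le0$. A negative term equals $-1$, and comes from a vertex that is fewer than $r$ generations above a point of $A$. There are at most $r|A|$ such vertices. So the positive terms sum to at most $r|A|$, and each $w$ with $n_r(w)\ge k$ contributes at least $k/2$.
\end{proof}

Thus most points of $A$ have many directions that $A$ does not use, and we can attach a second set in those directions with little overlap. A hyperbolic version of the Magic Lemma is used in a related way at $p_c$ in \cite{HutHyp}.

\begin{lemma}\label{lem:product}
There exist $r\ge1$ and $c>0$ such that $|AS_rA'|\ge c|A||A'|$ for all finite $A,A'\subseteq\Gamma$.
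\end{lemma}

\begin{proof}
Form a spanning tree of $G$ rooted at $o$ by joining each $g\ne o$ to one neighbour that is closer to $o$. Let $D'=2D+2\delta$, $M=|B(o,D')|$ and $A^+=B(A,D')$, so that $|A^+|\le M|A|$. Occupation will refer to the set $A^+$. Let $r>D$ be a large integer and put $r'=r-D$.

Let $(a,f,b)\in A\times S_r\times A'$ be aligned, and let $\gamma$ be the tree path from $o$ to $g=afb$. It is a geodesic of length at least $|a|+r'$. Put $w=\gamma_{|a|}$ and $w'=\gamma_{|a|+r'}$. Alignment gives $(o|g)_a\le D/2$, $(o|g)_{af}\le D/2$ and $|a|+r'\le|af|\le|a|+r$. By Lemma~\ref{lem:geom}(1),
\[
d(a,w)\le D'\qquad\text{and}\qquad d(af,w')\le D'.
\]
Call the aligned triple \emph{blocked} if $w'$ is occupied. Call $a\in A$ \emph{bad} if, for some $b\in A'$, at least $|S_r|/4$ values of $f$ give a blocked triple.

For fixed $a$ and $b$, each $w'$ arises from at most $M$ values of $f$, and $w$ takes at most $M$ values. So every bad $a$ is within distance $D'$ of a vertex $w$ with $n_{r'}(w)\ge|S_r|/(4M^2)$. By Lemma~\ref{lem:magic} there are at most $8M^4r|A|/|S_r|$ bad points. By \eqref{eq:growth} we can fix $r$, independently of $A$ and $A'$, so that this is at most $|A|/2$. By Lemma~\ref{lem:align}, at least $|A||A'||S_r|/4$ triples are then aligned and not blocked.

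For such a triple, the last vertex of $A^+$ on $\gamma$ lies between $w$ and $w'$, and so is within distance $r+D'$ of $a$. This vertex is determined by $g$. Hence each $g$ arises from at most $|B(o,r+D')||S_r|$ such triples, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Let $p_0\le p<p_*$. The expected size of the intersection of two independent copies of the cluster of $o$ is
\[
\cB_p:=\sum_x\tau_p(x)^2\le\|T_p\|_{2\to2}^2<\infty.
\]
In particular the set $A=\{x:\tau_p(x)\ge t/2\}$ is finite. By Lemma~\ref{lem:product} and induction, $(AS_r)^n$ has at least $(c|A|)^n$ elements. By \eqref{eq:harris}, $\tau_p\ge(p_0^rt/2)^n$ on this set. Therefore
\[
\bigl(c|A|\,p_0^{2r}t^2/4\bigr)^n\le\cB_p\qquad\text{for all }n.
\]
It follows that $|A|\le Ct^{-2}$, with $C$ independent of $p$. Now let $p\uparrow p_*$ and use left-continuity.
\end{proof}

The proposition shows that $\tau_*\in\ell^q$ for all $q>2$. Since $\tau_*(x)\ge p_0^{|x|}$, the function $e^{-\kappa|x|}$ is bounded by a positive power of $\tau_*(x)$ for each $\kappa>0$. We conclude that
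\begin{equation}\label{eq:threshold}
\lim_{|x|\to\infty}\tau_*(x)=0\qquad\text{and}\qquad\sum_xe^{-\kappa|x|}\tau_*(x)^2<\infty\quad\text{for every }\kappa>0.
\end{equation}
In particular $p_*<1$. We put $p_1=(1+p_*)/2$.

\subsection{Open paths follow geodesics}\label{sec:paths}

We say that $\bp\in[p_0,p_1]^E$ is \textbf{$\eta$-tame} if
\[
\tau_\bp(x,y)\le2e^{\eta d(x,y)}\tau_*(x,y)\qquad\text{for all }x,y.
\]
This property is preserved by translating $\bp$ and by increasing $\eta$. In this subsection and the next, $\bp$ is $(\eps/8)$-tame and we drop it from the notation. \emph{No constant depends on $\bp$.}

The first lemma, and its proof by random barriers, follow \cite[Lemma 2.6]{Gou}, with the BK inequality in place of the Markov property.

\begin{lemma}\label{lem:detour}
There exist $c,n_0>0$ such that if $n\ge n_0$, $a,b\in B(y,100n)$ and $(a|b)_y\le3\delta$, then
\[
\P\bigl(a\lr b\off B(y,n)\bigr)\le\exp(-e^{cn}).
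\]
\end{lemma}

\begin{proof}
We may assume that $y=o$ and that $|a|,|b|>n>3\delta$, so that $a\neq b$. Let $\phi(w)=\varrho(a,w)$. By \eqref{eq:visual} there are constants $c_0,C_0$ such that $\phi(b)\ge c_0$, and $|\phi(w)-\phi(w')|\le C_0e^{-\eps|w|}$ whenever $w,w'$ are neighbours.

Fix $\kappa>0$ with $\kappa(2+v/\eps)<\eps$. Put $N=\lceil e^{\kappa n}\rceil$ and $\Delta=c_0/(4N)$. Choose $\theta_1,\dots,\theta_N$ independently, with $\theta_i$ uniform in $[(4i-2)\Delta,(4i-1)\Delta]$, and define
\begin{align*}
W_i&=\{w:|w|>n,\ \theta_i\le\phi(w)\le\theta_i+C_0e^{-\eps|w|}\},\\
U_i&=\{w:|w|>n,\ (4i-2)\Delta\le\phi(w)\le4i\Delta\}.
\end{align*}
For large $n$ we have $W_i\subseteq U_i$, and the probability that $w\in W_i$ is at most
\[
h_i(w)^2:=CNe^{-\eps|w|}\mathbf 1(w\in U_i).
\]

On a simple path from $a$ to $b$ that avoids $B(o,n)$, the first vertex with $\phi\ge\theta_i$ belongs to $W_i$. So the path visits $W_1,\dots,W_N$ in order. We apply the BK inequality, average over the $\theta_i$, and use the Cauchy--Schwarz inequality repeatedly, to get
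\begin{align}
\P\bigl(a\lr b\off B(o,n)\bigr)
&\le\sum_{w_1,\dots,w_N}\tau(a,w_1)\tau(w_1,w_2)\cdots\tau(w_N,b)\prod_{i=1}^Nh_i(w_i)^2\nonumber\\
&\le\|h_1\tau(a,\cdot)\|_2\,\|h_N\tau(b,\cdot)\|_2\prod_{i=1}^{N-1}\Sigma_i^{1/2},\label{eq:barriers}
\end{align}
where $\Sigma_i=\sum_{u,w}h_i(u)^2\tau(u,w)^2h_{i+1}(w)^2$.

Suppose that $u\in U_i$ and $w\in U_{i+1}$, and let $g=u^{-1}w$. Then $\varrho(u,w)\ge2\Delta$, so that
\[
(o|g)_{u^{-1}}=(u|w)\le\eps^{-1}\log N+C.
\]
By Lemma~\ref{lem:geom}(2), $u^{-1}$ is within distance $\eps^{-1}\log N+C$ of any given geodesic from $o$ to $g$. Thus each $g$ comes from at most $C(1+|g|)N^{v/\eps}$ pairs $(u,w)$. Also $|u|+|w|\ge n+|g|/2$. Tameness and \eqref{eq:threshold} now give
\[
\Sigma_i\le CN^{2+v/\eps}e^{-\eps n}\sum_g(1+|g|)e^{-\eps|g|/4}\tau_*(g)^2\le\frac14
\]
for large $n$. Since $|w|\ge d(a,w)-100n$, they also give $\|h_1\tau(a,\cdot)\|_2^2\le CNe^{100\eps n}$, and likewise for $b$. Hence \eqref{eq:barriers} is at most $CNe^{100\eps n}2^{-N}$.
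\end{proof}

A path with arbitrarily distant endpoints that avoids a ball must contain a detour of this kind at some scale.

\begin{lemma}\label{lem:bypass}
There exist $c,m_0>0$ such that if $y$ lies on a geodesic from $x$ to $z$, $m\ge m_0$ and $Z\supseteq B(y,m)$, then
\[
\P(x\lr z\off Z)\le\sum_{\ell>m}\exp(-e^{c\ell})\sum_{a,b\in B(y,\ell)}\tau(x,a)\,\P(b\lr z\off Z).
\]
\end{lemma}

\begin{proof}
We may assume that $y=o$, so that $(x|z)=0$, and that $m\ge4\delta$. Consider the cones
\[
L=\{w:(w|x)\ge|w|/2\}\qquad\text{and}\qquad L'=\{w:(w|z)\ge|w|/2\},
\]
which contain $x$ and $z$ respectively. If $a\in L$ and $b\in L'$ lie outside $B(o,m)$, then $(x|a)$ and $(b|z)$ exceed $2\delta$, and two applications of \eqref{eq:hyp} give $(a|b)\le2\delta$. In particular $L\cap L'\subseteq B(o,m)$.

Take a simple open path from $x$ to $z$ that avoids $Z$. Let $a$ be its last vertex in $L$, let $b$ be its first vertex in $L'$ after $a$, and let $\ell=\max\{|a|,|b|\}>m$. The vertices strictly between $a$ and $b$ are outside $L\cup L'$.

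Suppose that $|a|=\ell$, the other case being symmetric. Then $|x|\ge(a|x)\ge\ell/2$. Let $y'$ be the vertex with $|y'|=\lceil\ell/4\rceil$ on a fixed geodesic from $o$ to $x$, and let $n=\lfloor\ell/20\rfloor$. Every $w\in B(y',n)$ satisfies
\[
(w|x)\ge|y'|-n\ge(|y'|+n)/2\ge|w|/2.
\]
So $B(y',n)$ is contained in $L$, and it contains neither $a$ nor $b$. The part of the path from $a$ to $b$ therefore avoids $B(y',n)$.

By \eqref{eq:hyp} we have $(a|y')\ge|y'|-\delta$, that is, $d(a,y')\le|a|-|y'|+2\delta$. Together with $d(b,y')\le|b|+|y'|$, this gives $(a|b)_{y'}\le(a|b)+\delta\le3\delta$. Moreover $a,b\in B(y',100n)$. If $m_0$ is large, Lemma~\ref{lem:detour} gives $\P(a\lr b\off B(y',n))\le\exp(-e^{c\ell})$. Since $y'$ and $n$ are determined by $a$ and $b$, the claim follows from the BK inequality and a union bound over $a$ and $b$.
\end{proof}

\begin{corollary}\label{cor:ancona}
There exist $C$ and $m_1$ such that the following hold.
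\begin{enumerate}
\item If $(x|z)_y\le3\delta$, then $\tau(x,z)\le C\tau(x,y)\tau(y,z)$.
\item If $Y$ is a set of vertices on a geodesic from $x$ to $z$ and $m\ge m_1$, then
\[
\P\bigl(x\lr z\off B(Y,m)\bigr)\le e^{-m^2|Y|}\,\tau(x,z).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For item 1, Lemma~\ref{lem:geom}(2) and \eqref{eq:harris} allow us to assume that $y$ is on a geodesic from $x$ to $z$. By the BK inequality,
\[
\tau(x,z)\le\sum_{w\in B(y,m_0)}\tau(x,w)\tau(w,z)+\P\bigl(x\lr z\off B(y,m_0)\bigr).
\]
For $a,b\in B(y,\ell)$ we have $\tau(x,a)\tau(b,z)\le p_0^{-2\ell}\tau(x,y)\tau(y,z)$ by \eqref{eq:harris}. The claim now follows from Lemma~\ref{lem:bypass}.

We prove item 2 by induction on $|Y|$, simultaneously for all $x$ and $z$. The case $Y=\emptyset$ is trivial. Otherwise let $y$ be the point of $Y$ closest to $x$, and for $\ell>m$ let $Y_\ell=Y\setminus B(y,2\ell)$. This set lies on a geodesic from $y$ to $z$ and satisfies $|Y|-2\ell-1\le|Y_\ell|<|Y|$. The sets $B(y,\ell)$ and $B(Y_\ell,m)$ are disjoint. For $b\in B(y,\ell)$, Harris' inequality and the induction hypothesis therefore give
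\[
\P\bigl(b\lr z\off B(Y,m)\bigr)\le p_0^{-\ell}\,\P\bigl(y\lr z\off B(Y_\ell,m)\bigr)\le p_0^{-\ell}e^{3\ell^3}e^{-m^2|Y|}\tau(y,z).
\]
By Lemma~\ref{lem:bypass},
\[
\P\bigl(x\lr z\off B(Y,m)\bigr)\le e^{-m^2|Y|}\tau(x,y)\tau(y,z)\sum_{\ell>m}|B(o,\ell)|^2p_0^{-2\ell}\exp(3\ell^3-e^{c\ell}).
\]
Choose $m_1\ge m_0$ so that the sum is at most $1$ for $m\geq m_1$. Then \eqref{eq:harris} completes the induction.
\end{proof}

\subsection{Distinct clusters do not travel together}\label{sec:arms}

We now improve on the BK inequality by a factor that is exponentially small in the distance for which two connections run in parallel. This is where percolation differs from branching random walk.

\begin{prop}\label{prop:arms}
There exist $c_1,C>0$ such that, for all vertices $x,z$ and all neighbours $y,y'$,
\[
\P(x\lr y,\ y'\lr z,\ x\nleftrightarrow z)\le Ce^{-c_1(x|z)_y}\,\tau(x,y)\tau(y,z).
\]
\end{prop}

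\begin{proof}
Fix an integer $m\ge m_1$ so large that, with $R=m+8\delta$, we have $e^{-m^2}p_0^{-2R}\le1/(4e^2)$. Let $\gamma$ be a geodesic from $y$ to $x$, and $\gamma'$ a geodesic from $y'$ to $z$. For $1\le j\le(x|z)_y$, the vertex $\gamma_j$ is within distance $8\delta$ of $\gamma'$. To see this, compare both geodesics with one from $y$ to $z$, using Lemma~\ref{lem:geom}(3) once from $y$ and once from $z$.

Let $k=\lfloor(x|z)_y/(3R)\rfloor$. We may assume that $k\ge1$, since otherwise the BK inequality suffices. The balls $Q_i=B(\gamma_{3Ri},R)$, $1\le i\le k$, are disjoint. Each contains a ball of radius $m$ centred on $\gamma$, and one centred on $\gamma'$. Call $Q_i$ \emph{full} if every edge with both endpoints in $Q_i$ is open. Let $J$ be the set of indices of full balls, and let $\mu=\E|J|$. The balls are full independently, and $\mu\ge ck$.

Let $\mathcal E$ be the event in the statement. It implies the increasing event that $x\lr y$ and $y'\lr z$ occur disjointly, whereas $\{|J|\le\mu/2\}$ is decreasing. The Harris, BK and Chernoff inequalities give
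\begin{equation}\label{eq:few}
\P(\mathcal E,\ |J|\le\mu/2)\le e^{-\mu/8}\tau(x,y)\tau(y',z).
\end{equation}

On $\mathcal E$, no full ball meets both the cluster of $x$ and the cluster of $z$. So if $|J|>\mu/2$, there is a set $I\subseteq J$ of size $\ell=\lceil\mu/4\rceil$ such that one of these clusters avoids $Q_I=\bigcup_{i\in I}Q_i$.

Fix $I$ of size $\ell$ and condition on $I\subseteq J$. The conditional law is again a product measure. Connections off $Q_I$ are unaffected, so Corollary~\ref{cor:ancona}(2) gives
\[
\P(x\lr y\off Q_I\mid I\subseteq J)\le e^{-m^2\ell}\tau(x,y).
\]
The other connection may profit from the full balls, but we claim that
\[
\P(y'\lr z\mid I\subseteq J)\le p_0^{-2R\ell}\tau(y',z).
\]
Indeed, fix the states of the edges that are not inside one of these $\ell$ balls. If $y'\lr z$ when the balls are full, we can choose a connecting path that visits each ball at most once and uses at most $2R$ edges in it. Without the conditioning, these edges are all open with probability at least $p_0^{2R\ell}$.

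The same two bounds hold with the roles of the connections exchanged. Moreover
\[
\sum_{|I|=\ell}\P(I\subseteq J)\le\mu^\ell/\ell!\le(4e)^\ell.
\]
Applying the BK inequality under each conditional law, we obtain
\begin{equation}\label{eq:many}
\P(\mathcal E,\ |J|>\mu/2)\le2\bigl(4e\cdot e^{-m^2}p_0^{-2R}\bigr)^\ell\tau(x,y)\tau(y',z)\le2e^{-\mu/4}\tau(x,y)\tau(y',z).
\end{equation}
To conclude, add \eqref{eq:few} and \eqref{eq:many} and use $\tau(y',z)\le p_0^{-1}\tau(y,z)$.
\end{proof}

We now fix $\eta=\min\{\eps/8,c_1/4\}$. Everything proved for $(\eps/8)$-tame parameters holds for $\eta$-tame parameters, with the same constants.

\begin{corollary}\label{cor:pivotal}
There exists $C_1$ such that, for every $\eta$-tame $\bp$ and all $x,z$,
\[
\sum_{e\in E}\P_\bp(e\text{ is pivotal for }x\lr z)\le C_1\,d(x,z)\,\tau_\bp(x,z).
\]
\end{corollary}

\begin{proof}
We may assume that $x\ne z$. Given that it is pivotal, an edge is closed with probability at least $1-p_1$. So by Proposition~\ref{prop:arms} the sum is at most
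\[
C\sum_ye^{-c_1(x|z)_y}\tau(x,y)\tau(y,z).
\]
Let $w$ be the projection of $y$ to a fixed geodesic from $x$ to $z$. By Corollary~\ref{cor:ancona}(1), \eqref{eq:harris} and tameness,
\[
\tau(x,y)\tau(y,z)\le C\tau(x,w)\tau(w,z)\tau(w,y)^2\le C\tau(x,z)\,e^{c_1d(w,y)/2}\tau_*(w,y)^2.
\]
Since $(x|z)_y\ge d(w,y)-3\delta$, the sum is at most
\[
C\bigl(d(x,z)+1\bigr)\tau(x,z)\sum_ge^{-c_1|g|/2}\tau_*(g)^2,
\]
and the last series converges by \eqref{eq:threshold}.
\end{proof}

\subsection{Completing the proof}\label{sec:complete}

It remains to show that some constant parameter larger than $p_*$ is tame.

\begin{lemma}\label{lem:bootstrap}
Let $s>0$ satisfy $p_*+s\le\min\{p_1,2p_*\}$ and $C_1s\le\eta$. Then
\[
\tau_{p_*+s}(x,z)\le e^{C_1s\,d(x,z)}\tau_*(x,z)\qquad\text{for all }x,z.
\]
\end{lemma}

\begin{proof}
For a finite set $F\subseteq E$ and $t\in[0,s]$, let $\bp(F,t)$ equal $p_*+t$ on $F$ and $p_*$ elsewhere. We show by induction on $|F|$ that
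\begin{equation}\label{eq:induction}
\tau_{\bp(F,t)}(x,z)\le e^{C_1t\,d(x,z)}\tau_*(x,z)\qquad\text{for all }x,z\text{ and all }t\in[0,s].
\end{equation}
This is trivial for $F=\emptyset$. Otherwise pick $e\in F$. Raising the parameter of $e$ from $p_*$ to $p_*+t$ multiplies the probability of any event by at most $2$. The induction hypothesis for $F\setminus\{e\}$ therefore shows that $\bp(F,t)$ is $\eta$-tame for every $t\in[0,s]$. Since $F$ is finite, $\tau_{\bp(F,t)}(x,z)$ is a polynomial in $t$. By Russo's formula and Corollary~\ref{cor:pivotal},
\[
\frac{d}{dt}\log\tau_{\bp(F,t)}(x,z)\le C_1d(x,z),
\]
and integrating gives \eqref{eq:induction}.

Finally, $\tau_{\bp(F,s)}(x,z)$ is at least the $\P_{p_*+s}$-probability that $x$ and $z$ are joined by an open path within $F$. The lemma follows on letting $F\uparrow E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twopoint}]
The constant parameter $p_*$ is $\eta$-tame. By Corollary~\ref{cor:ancona}(1), the sequence $C\max_{x\in S_n}\tau_*(x)$ is submultiplicative. It tends to zero by \eqref{eq:threshold}, so $\tau_*(x)\le Ce^{-c_2|x|}$ for some $c_2>0$.

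Take $s$ as in Lemma~\ref{lem:bootstrap} with also $C_1s\le c_2/4$, and let $p^+=p_*+s$. That lemma and \eqref{eq:threshold} give
\begin{equation}\label{eq:cube}
\tau_{p^+}(x)\le Ce^{-c_2|x|/2}\qquad\text{and}\qquad\sum_x\tau_{p^+}(x)^3<\infty.
\end{equation}
For $x\ne o$ we also have $\tau_{p^+}(x)\le1-(1-p^+)^{\deg(G)}<1$. Item 1 follows.

By Lemma~\ref{lem:bootstrap} and monotonicity, every $\bp\in[p_0,p^+]^E$ is $\eta$-tame. Item 2 is thus a case of Corollary~\ref{cor:ancona}(1). For the upper bound in item 3, raise the parameter from $p$ to $q$ on a finite set $F$, integrate Corollary~\ref{cor:pivotal} as before, and let $F\uparrow E$. For the lower bound we use the inequality $\tau_{q^\beta}(x,z)\le\tau_q(x,z)^\beta$, valid for $\beta\ge1$ \cite[Theorem 2.38]{Gri}. Taking $\beta=\log p/\log q$ and using item 1, we get
\[
\log\frac{\tau_q(x,z)}{\tau_p(x,z)}\ge(\beta-1)\log\frac1{\tau_q(x,z)}\ge c(q-p)d(x,z).\qedhere
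\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If there is a unique infinite cluster at $p$, Harris' inequality gives $\tau_p(x)\ge\P_p(o\lr\infty)^2>0$ for all $x$. Theorem~\ref{thm:twopoint}(1) and monotonicity rule this out for $p\le p^+$. Hence $p_u\ge p^+>p_{2\to2}$.
\end{proof}

\section{Further results}\label{sec:further}

We give two applications of Theorem~\ref{thm:twopoint}. Throughout, $p\in[p_0,p^+]$, so that Corollary~\ref{cor:ancona} applies. Both applications use the following estimate, whose random walk analogues appear in \cite{Gou,SWX}.

\begin{lemma}\label{lem:spheres}
For $j\in\{1,2\}$ there is a number $\omega_j(p)$ such that $\sum_{x\in S_n}\tau_p(x)^j\asymp e^{\omega_j(p)n}$. Moreover $\omega_j(q)-\omega_j(p)\asymp q-p$ for $p\le q\le p^+$.
\end{lemma}

\begin{proof}
Call the sum $H(n)$. Theorem~\ref{thm:twopoint}(2) gives $H(n+n')\le CH(n)H(n')$. Conversely, let $r=D+1$, and for each $(a,b)\in S_n\times S_{n'}$ choose $f\in S_r$ with $(a,f,b)$ aligned. By Lemma~\ref{lem:geom}(1), each product $afb$ arises from a bounded number of pairs. So \eqref{eq:harris} gives
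\[
H(n)H(n')\le C\sum_{i=0}^rH(n+n'+i)\le CH(n+n').
\]
The first claim follows from Fekete's lemma, and the second from Theorem~\ref{thm:twopoint}(3).
\end{proof}

\noindent\textbf{Critical exponents.}
Recall the \textbf{bubble diagram} $\cB_p=\sum_x\tau_p(x)^2$, and define the \textbf{triangle diagram} $\nabla_p=\sum_{x,z}\tau_p(o,x)\tau_p(x,z)\tau_p(z,o)$.

\begin{theorem}\label{thm:exponents}
For $p_0\le p<p_{2\to2}$,
\[
\cB_p\asymp(p_{2\to2}-p)^{-1},\qquad\|T_p\|_{2\to2}\asymp(p_{2\to2}-p)^{-2},\qquad\nabla_p\asymp(p_{2\to2}-p)^{-3}.
\]
\end{theorem}

For branching random walk on the same graph the corresponding exponents are $1/2$, $1$ and $3/2$ \cite{Gou}.

\begin{proof}
Let $p_0\le p<q\le p^+$. Project $y$ to a geodesic $\gamma$ from $x$ to $o$. Corollary~\ref{cor:ancona}(1), Theorem~\ref{thm:twopoint}(3) and \eqref{eq:harris} give
\[
\sum_y\tau_p(x,y)\tau_q(y)\le C\cB_q\sum_{w\in\gamma}\tau_p(x,w)\tau_q(w)\le C\cB_q\,\tau_q(x)\sum_{k\ge0}e^{-c(q-p)k}.
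\]
By the Schur test,
\begin{equation}\label{eq:schur}
\|T_p\|_{2\to2}\le C\cB_q/(q-p).
\end{equation}
Hence $\cB_q=\infty$, and so $\omega_2(q)\ge0$, for all $q\in(p_*,p^+]$. On the other hand $\omega_2(p_*)\le0$ by \eqref{eq:threshold}. Lemma~\ref{lem:spheres} now gives $\omega_2(p_*)=0$ and $\cB_p\asymp(p_*-p)^{-1}$ for $p<p_*$. Taking $q=(p+p_*)/2$ in \eqref{eq:schur} gives $\|T_p\|_{2\to2}\le C(p_*-p)^{-2}$.

Since $\nabla_p\le\|T_p\|_{2\to2}\cB_p$, all the remaining bounds follow once we show that $\nabla_p\ge c\cB_p^3$. Given $a,b,b'\in\Gamma$, use Lemma~\ref{lem:align} to choose $f,f'\in S_{D+1}$ such that $(a,f,b)$, $(a,f',b')$ and $((fb)^{-1},f',b')$ are all aligned. Put $x=afb$ and $z=af'b'$. The products $(o|x)_a$, $(o|z)_a$ and $(x|z)_a$ are at most $D/2$, so $|a|$ is within $D$ of $(x|z)$. By Lemma~\ref{lem:geom}(1), each pair $(x,z)$ arises from a bounded number of triples $(a,b,b')$. By \eqref{eq:harris},
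\[
\tau_p(o,x)\tau_p(x,z)\tau_p(z,o)\ge c\,\tau_p(a)^2\tau_p(b)^2\tau_p(b')^2,
\]
and summing over $a,b,b'$ finishes the proof.
\end{proof}

\noindent\textbf{Limit sets.}
The \textbf{limit set} of a cluster is its set of accumulation points in $\partial\Gamma$. Its dimension was studied by Lalley \cite{Lalley} in the planar case. On the product of a tree with $\mathbb Z^d$, the analogous dimension jumps at $p_{2\to2}$ \cite{HP}.

\begin{theorem}\label{thm:dimension}
For $p_c<p\le p^+$, the limit set of every infinite cluster almost surely has Hausdorff dimension $\omega_1(p)/\eps$ with respect to $\varrho$. In particular, this dimension is Lipschitz and strictly increasing on $(p_c,p^+]$.
\end{theorem}

\begin{proof}
Write $\tau=\tau_p$ and $\omega=\omega_1(p)$, and let $K$ be the cluster of $o$. The expected size of $K$ is infinite above $p_c$, so $\omega>0$ by Lemma~\ref{lem:spheres}.

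\emph{Upper bound.} By Corollary~\ref{cor:ancona}(2) and Borel--Cantelli, almost surely all but finitely many $z\in K$ have the following property: every vertex on every geodesic from $o$ to $z$ is within distance $|z|^{2/3}$ of $K$. We claim that, for all large $n$, every geodesic $\gamma$ from $o$ to a point $z\in K$ with $|z|\ge n$ satisfies $d(\gamma_n,K)\le3n^{2/3}$.

This is immediate if $|z|\le2n$. Otherwise, by downward induction on $n$, there is $z'\in K$ with $d(z',\gamma_{2n})\le3(2n)^{2/3}\le n$. Then $(z|z')\ge n$ and $n\le|z'|\le3n$. Lemma~\ref{lem:geom}(3) gives $d(\gamma_n,K)\le(3n)^{2/3}+4\delta\le3n^{2/3}$, as claimed.

Thus the limit set is covered by $\varrho$-balls of radius $e^{-\eps n+o(n)}$ centred at the points of $K\cap B(o,n+3n^{2/3})$. By Markov's inequality and Borel--Cantelli there are at most $e^{\omega n+o(n)}$ such points, so the dimension is at most $\omega/\eps$.

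\emph{Lower bound.} Projecting $y$ to a geodesic $\gamma$ from $u$ to $w$, and using Corollary~\ref{cor:ancona}(1), \eqref{eq:harris} and \eqref{eq:cube}, we find that
\begin{equation}\label{eq:leg}
\sum_y\tau(u,y)\tau(y,w)^2\le C\sum_{w'\in\gamma}\tau(u,w')\tau(w',w)^2\sum_g\tau(g)^3\le C\tau(u,w).
\end{equation}
Let $x,z\in S_n$, and let $w$ be the projection of $z$ to a geodesic from $o$ to $x$, so that $|w|=\lfloor(x|z)\rfloor$. For any $y$, \eqref{eq:hyp} shows that at least two of $(o|y)_w$, $(x|y)_w$ and $(z|y)_w$ are at most $3\delta$. The BK inequality, Corollary~\ref{cor:ancona}(1) and \eqref{eq:leg} then give
\[
\P_p(x,z\in K)\le\sum_y\tau(o,y)\tau(y,x)\tau(y,z)\le C\tau(o,w)\tau(w,x)\tau(w,z).
\]

Let $\nu_n$ be $e^{-\omega n}$ times the counting measure on $K\cap S_n$. By Lemma~\ref{lem:spheres} its expected mass is at least $c$, and for $0\le\alpha<\omega/\eps$,
\[
\E\iint e^{\eps\alpha(x|z)}\,d\nu_n(x)\,d\nu_n(z)\le C\sum_{k\ge0}e^{(\eps\alpha-\omega)k}<\infty.
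\]
By the Paley--Zygmund and Markov inequalities, with positive probability there is a subsequence along which the masses are bounded away from zero and these integrals are bounded. By \eqref{eq:visual}, any weak limit along it is a nonzero measure of finite $\alpha$-energy carried by the limit set. Frostman's criterion shows that the limit set has dimension at least $\alpha$ with positive probability.

Each element of $\Gamma$ acts on $\partial\Gamma$ by a bi-Lipschitz map, so this is an invariant property of clusters. By the indistinguishability theorem \cite{LS99} and ergodicity, an invariant property that holds for some infinite cluster with positive probability holds almost surely for all of them. Now let $\alpha\uparrow\omega/\eps$.
\end{proof}

\end{document}
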